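\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sd}{sd}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\allowdisplaybreaks

\title[Hypersurfaces with $n-1$ constant power sums]{\textbf{Hypersurfaces with $n-1$ constant power sums are isoparametric for $n\geq 12$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M^n$ be a closed hypersurface of $S^{n+1}$ with shape operator $A$, and suppose that $\tr(A^k)$ is constant for $k=1,\dots,n-1$. We prove that $M^n$ is isoparametric if $n\geq12$. No condition is placed on the sign of the scalar curvature or on the multiplicities of the principal curvatures. In these dimensions this removes the curvature hypothesis from the hypersurface theorems of Tang--Wei--Yan and Tang--Yan. For sufficiently large $n$, completeness can replace closedness.
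\end{abstract}

\maketitle

\section{\textbf{Introduction}}

A hypersurface of a sphere is called isoparametric if its principal curvatures are constant. Much work on recognizing these hypersurfaces is motivated by the following problem.

\vspace{2mm}
\noindent\textbf{Chern's conjecture (strong version).} \emph{Every closed minimal hypersurface of $S^{n+1}$ with constant scalar curvature is isoparametric.}
\vspace{2mm}

All hypersurfaces below are connected and immersed. We write $A$ for the shape operator, $R_M$ for the scalar curvature, and
$$f_k=\tr(A^k),\qquad H=f_1,\qquad S=f_2 .$$
For $n=3$, de Almeida and Brito \cite{dB90} proved that a closed hypersurface with constant $H$, constant $S$ and $R_M\geq0$ is isoparametric. Their method was carried to higher dimensions in two steps.

\begin{thm}[Tang, Wei and Yan \cite{TWY20}]\label{TWY}
Let $M^n$ $(n>3)$ be a closed Riemannian manifold with $\int_MR_M\geq0$, and let $A$ be a symmetric Codazzi tensor with $n$ distinct eigenvalues at every point. If $\tr(A^k)$ is constant for $k=1,\dots,n-1$, then the eigenvalues of $A$ are constant. In particular, a hypersurface of $S^{n+1}$ satisfying these conditions is isoparametric.
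\end{thm}

\begin{thm}[Tang and Yan \cite{TY23}]\label{TY}
A closed hypersurface $M^n$ $(n>3)$ of $S^{n+1}$ with $R_M\geq0$ and constant $f_1,\dots,f_{n-1}$ is isoparametric.
\end{thm}

Cheng, Lipa and Zhou \cite{CLZ26} gave another proof of Theorem \ref{TY} and some variants of it, also under the hypothesis $R_M\geq0$. Whether this hypothesis can be dropped in general dimension is asked explicitly by Tao \cite{Tao26}.

The answers known to us concern small $n$. For $n=3$ the hypothesis was removed by Chang \cite{Cha93} and by Cheng and Wan \cite{CW93}. For $n=4$ it was removed by Deng, Gu and Wei \cite{DGW17} for minimal Willmore hypersurfaces, by He, Xu and Zhao \cite{HXZ26} for minimal hypersurfaces, and by Deng and Kou \cite{DK26} for Willmore hypersurfaces. For minimal hypersurfaces with $n=5$, Tao \cite{Tao26} replaced it by other inequalities on the principal curvatures.

Our main result answers the question in every dimension $n\geq12$, for any value of the mean curvature.

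\begin{thm}\label{main}
Let $M^n$ $(n\geq12)$ be a closed hypersurface of $S^{n+1}$. If $f_1,\dots,f_{n-1}$ are constant, then $M^n$ is isoparametric.
\end{thm}

An isoparametric hypersurface has $g\in\{1,2,3,4,6\}$ distinct principal curvatures \cite{Mun80} and $R_M\geq0$ \cite{TY23}. If it is minimal, then $S=(g-1)n$ \cite{PT83}. This gives the following consequence.

\begin{cor}
Let $M^n$ $(n\geq12)$ be a closed hypersurface of the unit sphere with constant $f_1,\dots,f_{n-1}$. Then
\begin{itemize}
\item[(a)] $R_M\geq0$, and there are at most six distinct principal curvatures;
\item[(b)] if $M^n$ is minimal, then $S\in\{0,n,2n,3n,5n\}$.
\end{itemize}
\end{cor}

In large dimensions compactness is not needed either.

\begin{thm}\label{complete}
There is an integer $n_0$ such that, for $n\geq n_0$, every complete hypersurface $M^n$ of $S^{n+1}$ with constant $f_1,\dots,f_{n-1}$ is isoparametric.
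\end{thm}

\begin{rem}
The curvature hypothesis cannot be dropped for general Codazzi tensors. Choose a polynomial $F$ of degree $n$ and a nonconstant periodic function $t(s)$ such that $F-t(s)$ has simple real roots $\lambda_1<\dots<\lambda_n$. Define functions $\phi_j$ of $t$ by $d\log\phi_j=d\lambda_j/(\lambda_n-\lambda_j)$. On the torus with metric $\sum_{j<n}\phi_j^2dy_j^2+ds^2$, the tensor $\mathrm{diag}(\lambda_1,\dots,\lambda_n)$ is Codazzi. Its first $n-1$ power sums are constant, but its eigenvalues are not.
\end{rem}

We do not settle the dimensions $4\leq n\leq11$. The first step of our proof does hold there, and it gives a one-sided form of Cartan's identity \cite{Car38}.

\begin{prop}\label{cartan}
Let $M^n$ be a closed, non-isoparametric hypersurface of the unit sphere with constant $f_1,\dots,f_{n-1}$. At a maximum point of the largest principal curvature $\lambda_n$, this curvature is simple and
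$$\sum_{j<n}\frac{1+\lambda_n\lambda_j}{\lambda_n-\lambda_j}\leq0 .$$
\end{prop}

This inequality forces $\lambda_n$ to be almost constant when $n\geq12$. If $\lambda_n$ were exactly constant, its lines of curvature would be circles, and half a turn around one of them would change the sign of the shape operator of the focal submanifold. That symmetry is classical and is central in M\"unzner's work \cite{Mun80}. We prove that it holds up to an error controlled by the variance of $\lambda_n$, and then show that this is impossible unless the variance is zero.

The use of the characteristic polynomial follows \cite{TY23, CLZ26}. The study of extreme points of the remaining power sum goes back to Peng and Terng \cite{PT83}. Theorems \ref{TWY} and \ref{TY} are not used in the proof.

\section{Fundamental identities}

We shall rescale later, so let the ambient sphere have curvature $c>0$. Put $m=n-1$ and let $\lambda$ be the largest principal curvature. Throughout, $f_1,\dots,f_{m}$ are constant. By Newton's identities there is a fixed monic polynomial $F$ with
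\begin{equation}\label{F}
\det(x-A)=F(x)-F(\lambda),\qquad F(\lambda)=(-1)^{m}\det A .
\end{equation}
Thus $M$ is isoparametric if and only if $\lambda$ is constant. A dot denotes the derivative with respect to $\lambda$, and $|\cdot|$ is the Hilbert--Schmidt norm.

In this section we work on the open set where $\lambda$ is simple, hence smooth. The other principal curvatures may have any multiplicities. Let $e$ be a unit eigenvector field for $\lambda$. Let $E=e^\perp\subset TM$ carry the induced connection $\nabla^E$, and let $e_1,\dots,e_m$ be a local orthonormal frame of $E$. Define
$$W=(\lambda-A|_E)^{-1}>0,\qquad p_k=\tr(W^k),\qquad \psi(z)=\det(z-W).$$
Let $h_k$ be the complete homogeneous symmetric polynomial of degree $k$ in the eigenvalues of $W$. In particular,
\begin{equation}\label{hk}
h_1=p_1,\qquad h_2=\tfrac12(p_1^2+p_2),\qquad p_k\leq h_k,\qquad h_3\leq p_1h_2 .
\end{equation}
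For $X\in TM$, let $C_X:E\to E$ be $\nabla_XA$ followed by projection to $E$. Then
\begin{equation}\label{dW}
\nabla^E_XW=WC_XW-(X\lambda)W^2 .
\end{equation}

\begin{lem}
The quantities $\psi$, $p_k$, $h_k$ are rational functions of $\lambda$. We have $\det W=1/\dot F(\lambda)$, $2p_1=\ddot F(\lambda)/\dot F(\lambda)$, and, for $k\geq1$,
\begin{gather}
F(\lambda)-F(\lambda-s)=s\dot F(\lambda)\det(1-sW),\label{Fs}\\
\dot\psi=z^n+z^2\partial_z\psi-(nz+2p_1)\psi,\label{psi}\\
\dot p_k=-k(h_{k+1}+p_{k+1}),\qquad \tr(W^kC_X)=-h_k\,X\lambda .\label{tr}
\end{gather}
\end{lem}

\begin{proof}
The statements up to \eqref{Fs} follow by factoring \eqref{F}. Putting $s=1/z$ gives
$$\psi=z^n\,\frac{F(\lambda)-F(\lambda-1/z)}{\dot F(\lambda)} .$$
The operator $\partial_\lambda-z^2\partial_z$ annihilates $\lambda-1/z$, and applying it gives \eqref{psi}. Divide \eqref{psi} by $\psi$ and use the expansions
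$$\frac{\dot\psi}{\psi}=-\sum_{k\geq1}\frac{\dot p_k}{kz^k},\qquad \frac{z^n}{\psi}=\sum_{k\geq0}h_kz^{1-k},\qquad \frac{z^2\partial_z\psi}{\psi}=\sum_{k\geq0}p_kz^{1-k}.$$
This gives $\dot p_k$. For the last formula, use \eqref{dW} to differentiate $\log\det W$ if $k=1$, and $p_{k-1}$ if $k\geq2$.
\end{proof}

A prime denotes $\nabla^E_e$. For $X\in E$ put $D_X=\nabla^E_{WX}$. For a function $\phi$, define $D\phi\in E$ by $\la D\phi,X\ra=(WX)\phi$. For a section $Y$ of $E$, let $DY$ be the endomorphism $X\mapsto D_XY$. Set
\begin{gather*}
v=\lambda',\qquad N=D\lambda,\qquad q=\la WN,N\ra,\qquad \varphi=h_2v,\\
Z=WC_eW,\qquad GX=D_XN-\la WN,X\ra N,\\
B=(c+\lambda A)W=(c+\lambda^2)W-\lambda,\qquad b(\lambda)=\tr B=(c+\lambda^2)p_1-m\lambda .
\end{gather*}
The endomorphisms $Z$ and $B$ are symmetric.

\begin{lem}
We have
\begin{gather}
W'=Z-vW^2,\qquad Z'=-B+G-vZW,\label{ode}\\
\varphi'+\tr G+h_3v^2=b(\lambda).\label{ell}
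\end{gather}
\end{lem}

\begin{proof}
Differentiating $Ae=\lambda e$ and using the Codazzi equation gives $\nabla_ee=N$ and $\nabla_{WX}e=ZX$ for $X\in E$. The Codazzi equation also shows that $C_{WX}WY$ is symmetric in $X,Y\in E$. Hence \eqref{dW} gives, for sections $X,Y$ of $E$,
\begin{align}
[e,WX]&=WX'-vW^2X-\la WN,X\ra e,\label{br1}\\
[WX,WY]&=W(D_XY-D_YX)-\la N,X\ra W^2Y\label{br2}\\
&\qquad+\la N,Y\ra W^2X+\la[Z,W]X,Y\ra e .\nonumber
\end{align}
The first equation in \eqref{ode} is a case of \eqref{dW}. By the Gauss equation,
$$-BX=R(e,WX)e=\nabla_e(ZX)-\nabla_{WX}N-\nabla_{[e,WX]}e .$$
In view of \eqref{br1}, the $E$-component of this is the second equation in \eqref{ode}. Its trace is \eqref{ell}, because $\tr Z=-h_2v$ and $\tr(ZW)=-h_3v$ by \eqref{tr}.
\end{proof}

Let $\Div$ be the divergence with respect to the measure $d\mu=\dot F(\lambda)^{1/2}\,d\mathrm{vol}$. Put
$$\mathcal R=\sum_T\big((\tr T)T-T^2\big),\qquad T\ \text{running through}\ \sqrt c\,W,\ \lambda W-1,\ Z .$$
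The last identity in the next lemma is a Bochner formula for $D$.

\begin{lem}
We have $\Div e=0$ and
\begin{align}
\Div(\varphi e+WN)&=b-q-h_3v^2,\label{I}\\
\Div\big(\varphi'WN-\la D\varphi,N\ra e\big)&=\varphi'\tr G-\la D\varphi,N'-vWN\ra,\label{II}\\
\Div\big(WGN-(\tr G)WN\big)&=|G|^2-(\tr G)^2-\tfrac12v^2|[Z,W]|^2\label{III}\\
&\quad+\la\mathcal RN,N\ra+\la[Z,W]N',N\ra\nonumber\\
&\quad+|N|^2\tr(GW)-\la GWN,N\ra .\nonumber
\end{align}
\end{lem}

\begin{proof}
Note that $\Div X=\mathrm{div}X+p_1X\lambda$. Since $\mathrm{div}\,e=\tr(WC_e)=-p_1v$, we get $\Div e=0$. For a section $Y$ of $E$, \eqref{dW} and the Codazzi equation give
$$\mathrm{div}(WY)=\tr DY+\tr(WC_{WY})-2\la WN,Y\ra .$$
Here one copy of $-\la WN,Y\ra$ comes from \eqref{dW}, and the other is $\la\nabla_e(WY),e\ra$. By \eqref{tr},
\begin{equation}\label{div}
\Div(WY)=\tr DY-2\la WN,Y\ra .
\end{equation}
In particular $\Div(WN)=\tr G-q$, so \eqref{I} follows from \eqref{ell}. Applying \eqref{br1} to a function $\phi$ gives
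\begin{equation}\label{comm}
D(\phi')=(D\phi)'+vWD\phi+\phi'WN .
\end{equation}
The case $\phi=\varphi$ yields \eqref{II}.

Now put $P=DN$. The Gauss equations for $M$ and for $E\subset TM$ show that the curvature of $\nabla^E$ satisfies
$$R^E(WX,WY)\xi=\sum_T\big(\la TY,\xi\ra TX-\la TX,\xi\ra TY\big).$$
By \eqref{br2},
\begin{align*}
(D_XP)Y-(D_YP)X&=R^E(WX,WY)N-\la N,X\ra PWY\\
&\qquad+\la N,Y\ra PWX+\la[Z,W]X,Y\ra N' .
\end{align*}
Take $X=e_j$ and $Y=N$, pair with $e_j$, and sum over $j$. It follows that
\begin{align*}
\tr D\big(PN-(\tr P)N\big)&=\tr(P^2)-(\tr P)^2+\la\mathcal RN,N\ra+\la[Z,W]N',N\ra\\
&\qquad+|N|^2\tr(PW)-\la PWN,N\ra .
\end{align*}
Neither the vector $PN-(\tr P)N$ nor the last line changes if $P$ is replaced by $G$. Moreover,
$$\tr(G^2)-(\tr G)^2=\tr(P^2)-(\tr P)^2-2\la WN,PN-(\tr P)N\ra .$$
Finally $G-G^t=v[Z,W]$ by \eqref{ode}, so $\tr(G^2)=|G|^2-\frac12v^2|[Z,W]|^2$. Now \eqref{div} gives \eqref{III}.
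\end{proof}

\begin{proof}[Proof of Proposition \ref{cartan}]
By \eqref{F} and Rolle's theorem, all roots of $\dot F$ are real and at most $\min\lambda$. So $\lambda$ is simple wherever $\lambda>\min\lambda$. At a critical point of $\lambda$, \eqref{ell} reads
\begin{equation}\label{crit}
h_2\nabla^2\lambda(e,e)+\sum_j\nabla^2\lambda(We_j,We_j)=b(\lambda).
\end{equation}
Hence $b(\max\lambda)\leq0$. For $c=1$ this is the assertion.
\end{proof}

\section{Proof of Theorem \ref{main}}

Suppose that $\lambda$ is not constant. Passing to a double cover if necessary, choose a unit normal with $H\geq0$. Then $\max\lambda>0$. Rescale the ambient sphere so that the range of $\lambda$ is
$$J=[1-\delta,1],\qquad\delta>0 .$$
All numerical estimates below use $m\geq11$.

We need two elementary facts about symmetric $m\times m$ matrices. First, if $V>0$, $a\geq1$ and $\tr(V+V^{-1}-2)\leq\theta\leq a+a^{-1}-2$, then
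\begin{equation}\label{el1}
a^{-1}\leq V\leq a,\qquad |V-1|^2\leq a\theta .
\end{equation}
Indeed, $(V-1)^2=V(V+V^{-1}-2)$. Second, if $|T|^2\leq mr^2$, then Maclaurin's inequalities for the eigenvalues of $T^2$ give
\begin{equation}\label{el2}
|\det T|\leq r^m,\qquad|\cof T|\leq\sqrt m\,r^{m-1},
\end{equation}
where $\cof T$ is the cofactor matrix.

\subsection{Pointwise estimates}
For $\lambda_0\in J$, to be chosen later, set
$$u=\lambda-\lambda_0,\qquad\kappa=\sqrt{c+\lambda_0^2},\qquad w=\lambda_0/\kappa^2,\qquad U=w^{-1}W-1 .$$
Then
\begin{equation}\label{BU}
B=\lambda_0U+u\big((\lambda+\lambda_0)W-1\big).
\end{equation}

\begin{lem}\label{point}
The principal curvature $\lambda$ is simple everywhere, and
\begin{itemize}
\item[(a)] $m^2\delta\leq0.095$, $\ \kappa\geq0.999$, $\ 0.91\leq w\leq1.001$;
\item[(b)] $p_1\leq1.02m$, $\ |W|\leq0.36m$, $\ 0.45m^2\leq h_2\leq0.6m^2$, $\ |\dot b|\leq0.71m^2$;
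\item[(c)] $|\tr U|\leq0.08$, $\ |U|^2\leq3$, $\ W\leq2.74$;
\item[(d)] $|\nabla\lambda|\leq0.11/m$, $\ |Z|\leq16$, $\ |ZW|\leq44$, $\ |[Z,W]|\leq44$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\tr W^{-1}=n\lambda-H\leq n\lambda$, so $\lambda p_1\geq m^2/n$ by the Cauchy--Schwarz inequality. The inequality $b(1)\leq0$ says that $(1+c)p_1(1)\leq m$. Therefore
$$c\leq1/m,\qquad p_1(1)\leq m,\qquad\dot F(1)=1/\det W\geq1 .$$
At $\lambda=1$, apply \eqref{el1} to $V=W^{-1}=1-A|_E$ with $\theta=1-H$ and $a=2.62$. This gives
$$H\leq1,\qquad S\leq1+2.62(1-H)\leq3.62,\qquad |f_3|\leq1.62S .$$
Simons' formula for constant mean curvature \cite{Sim68, NS69} is
$$\tfrac12\Delta S=|\nabla A|^2+c(nS-H^2)+Hf_3-S^2 .$$
Since $H,S,f_3$ are constant, it follows that everywhere on $M$
\begin{equation}\label{nablaA}
|\nabla A|^2\leq S(S+1.62H)\leq3.62^2 .
\end{equation}

(a) Put $\eta=(2.625/m)^{(m-1)/2}$. The sequence $m^3\eta$ decreases for $m\geq11$, and its value at $m=11$ shows that $\eta\leq1.04m^{-3}$. Where $\lambda\geq0.999$, we have $S-\lambda^2\leq2.625$. At such points \eqref{el2}, applied to the other $m$ principal curvatures, gives
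\begin{equation}\label{detA}
|\det A|\leq0.49\eta\leq0.51m^{-3},\qquad|\cof A|^2\leq(m+0.24)\eta^2 .
\end{equation}
Let $s=1.04m^{-3}<0.001$. If $\delta\geq s$, then \eqref{F} and \eqref{detA} give $F(1)-F(1-s)\leq1.02m^{-3}$. But \eqref{Fs} gives
$$F(1)-F(1-s)\geq s(1-ms)>1.03m^{-3}.$$
Hence $\delta<1.04m^{-3}$. Together with $c\leq1/m$, this proves (a).

Differentiating \eqref{Fs} in $s$ at $\lambda=1$ gives
$$\dot F(1-s)\geq(1-2ms)\dot F(1)\geq0.98\qquad(0\leq s\leq\delta).$$
So $\lambda$ is simple everywhere.

(b) By Rolle's theorem $\ddot F$ is increasing on $J$. Thus
$$p_1=\frac{\ddot F}{2\dot F}\leq\frac{m}{1-2m\delta}\leq m+0.2 .$$
Apply \eqref{el1} to $V=W$ with $\theta=1.2$ and $a=3$. We get $p_2=|W-1|^2+2p_1-m\leq m+4$. The upper bounds for $p_1$, $|W|$ and $h_2$ follow, and so does $h_2+p_2\leq0.71m^2$. Also $h_2\geq\frac{n}{2m}p_1^2\geq\frac{m^3}{2n}\geq0.45m^2$. By \eqref{tr},
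$$-\dot b=(c+\lambda^2)(h_2+p_2)-2\lambda p_1+m .$$
This lies between $-m-0.4$ and $0.71m^2+1.71m-2m^2/n\leq0.71m^2$.

(c) By \eqref{crit}, $b(1-\delta)\geq0\geq b(1)$. Hence $|b|\leq0.71m^2\delta\leq0.068$ on $J$. The trace of \eqref{BU} gives $\lambda_0|\tr U|\leq0.068+\delta(m+0.4)$, so $|\tr U|\leq0.08$. Since $w\leq1/\lambda_0$, we also have $\tr(wW^{-1})\leq n/(1-\delta)\leq n+0.01$. Now apply \eqref{el1} to $V=w^{-1}W$ with $\theta=1.09$ and $a=2.73$.

(d) By \eqref{F}, $\dot F(\lambda)|\nabla\lambda|\leq|\cof A|\,|\nabla A|$. The first bound follows from \eqref{nablaA}, \eqref{detA} and $\dot F\geq0.98$. Since $\nabla A$ is totally symmetric, $3|C_e|^2\leq|\nabla A|^2$. Hence $|Z|\leq2.74^2\cdot3.62/\sqrt3\leq16$. The last two bounds hold because the eigenvalues of $W$ lie in $(0,2.74]$.
\end{proof}

\subsection{Integral estimates}
Passing to a double cover again if necessary, we may assume that $e$ is globally defined. Normalize $\mu$ to be a probability measure. All integrals, and the $L^2$ norm $\|\cdot\|$, refer to $\mu$. Choose $\lambda_0=\int\lambda$ and put $\ep=\|u\|$, so that $0<\ep\leq\delta$.

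Write $\sd(\phi)=\min_{a\in\mathbb R}\|\phi-a\|$ for the standard deviation of a function. From $2\sd(\phi)^2=\iint(\phi(y_1)-\phi(y_2))^2$ and the mean value theorem, a smooth function $\phi$ of $\lambda$ satisfies
\begin{equation}\label{sd}
\ep\min_J|\dot\phi|\leq\sd(\phi)\leq\ep\max_J|\dot\phi| .
\end{equation}

\begin{lem}\label{int}
We have $\|v\|\leq1.27\ep$ and $\|G\|\leq1.7m^2\ep$.
\end{lem}

\begin{proof}
We use Lemma \ref{point} throughout. Put $Q=h_2v^2+|N|^2$. By \eqref{hk}, $0\leq q+h_3v^2\leq p_1Q$. Multiply \eqref{I} by $u$ and integrate. Since $\int u=0$, \eqref{sd} gives
$$\int Q=-\int ub+\int u(q+h_3v^2)\leq0.71m^2\ep^2+0.009\int Q .$$
Therefore
\begin{equation}\label{H1}
\|N\|^2\leq\int Q\leq0.72m^2\ep^2,\qquad\|v\|^2\leq1.6\ep^2 .
\end{equation}
Integrating \eqref{I} itself gives $0\leq\int b\leq1.02m\int Q\leq0.01m^2\ep$. Hence $\|b\|\leq0.72m^2\ep$ by \eqref{sd}. Since $h_3|v|\leq p_1h_2|v|\leq0.07m^2$, \eqref{ell} gives
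\begin{equation}\label{sum}
\|\varphi'+\tr G\|\leq0.81m^2\ep .
\end{equation}

Next we separate the two terms in \eqref{sum}. By \eqref{comm}, $Dv=N'+2vWN$. Thus
$$D\varphi=h_2(N'+\xi),\qquad \xi=v\big(2W+\dot h_2/h_2\big)N .$$
By \eqref{tr} and \eqref{hk}, $|\dot h_2|=p_1(h_2+p_2)+h_3+p_3\leq4p_1h_2$. So $|\xi|\leq0.51|N|$, while $|vWN|\leq0.03|N|$. It follows that
$$\la D\varphi,N'-vWN\ra\geq h_2\big(\tfrac12|N'|^2-0.17|N|^2\big).$$
By \eqref{II}, the integral of the left side is $\int\varphi'\tr G$. Squaring \eqref{sum}, we obtain
\begin{equation}\label{H2}
\begin{split}
\|\varphi'\|^2+\|\tr G\|^2+\int h_2|N'|^2&\leq(0.81^2+0.34\cdot0.6\cdot0.72)\,m^4\ep^2\\
&\leq0.81m^4\ep^2 .
\end{split}
\end{equation}

It remains to estimate the terms of \eqref{III}. The contribution of $\sqrt c\,W$ to $\mathcal R$ is nonnegative. The operator $\lambda W-1$ has eigenvalues in $[-1,1.74]$ and trace in $[-1,1]$. Also $|Z|\leq16$ and $|\tr Z|=h_2|v|\leq0.066m$. Hence
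$$\mathcal R\geq-(5+256+1.06m)\geq-2.3m^2 .$$
Furthermore,
\begin{gather*}
|\la[Z,W]N',N\ra|\leq44|N'||N|\leq h_2|N'|^2+9|N|^2,\\
\big||N|^2\tr(GW)-\la GWN,N\ra\big|\leq|N|^2|W||G|\leq0.01|G|^2+|N|^2 .
\end{gather*}
In the second line, the expression being estimated is $|N|^2\tr(GW\Pi)$, where $\Pi$ is the projection onto $N^\perp$, and we used $|N||W|\leq0.11$. Integrating \eqref{III} and using \eqref{H1} and \eqref{H2}, we get
$$0.99\|G\|^2\leq0.81m^4\ep^2+968\|v\|^2+(2.3m^2+10)\|N\|^2\leq2.7m^4\ep^2 .$$
This proves the lemma.
\end{proof}

\subsection{Half a turn along the lines of curvature}
By \eqref{ode} and \eqref{BU},
$$wU'=Z+\mathcal E_1,\qquad Z'=-\kappa^2wU+\mathcal E_2,$$
where
$$\mathcal E_1=-vW^2,\qquad\mathcal E_2=G-vZW-u\big((\lambda+\lambda_0)W-1\big).$$
Lemma \ref{point} gives $|W^2|\leq m$ and $|(\lambda+\lambda_0)W-1|\leq2|W|+\sqrt m\leq1.1m$. By Lemma \ref{int},
$$\|\mathcal E_1\|\leq0.12m^2\ep,\qquad\|\mathcal E_2\|\leq(1.7m^2+56+1.1m)\ep\leq2.3m^2\ep .$$

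Let $\sigma$ be the time $\pi/\kappa$ map of the flow of $e$. For $y\in M$, let $\widetilde U(y)$ be $U(\sigma y)$, carried back to $y$ by $\nabla^E$-parallel transport along the flow line. If $s$ is arc length on that line, then
$$\big(-w\cos(\kappa s)\,U+\kappa^{-1}\sin(\kappa s)\,Z\big)'=-\cos(\kappa s)\,\mathcal E_1+\kappa^{-1}\sin(\kappa s)\,\mathcal E_2 .$$
Integrate from $0$ to $\pi/\kappa$. The flow preserves $\mu$, because $\Div e=0$. So Minkowski's inequality gives
\begin{equation}\label{half}
w\|\widetilde U+U\|\leq2\kappa^{-1}\|\mathcal E_1\|+2\kappa^{-2}\|\mathcal E_2\|\leq5m^2\ep .
\end{equation}

We apply this to the two functions of $\lambda$
$$\chi_+=\det(\tfrac13-U),\qquad\chi_-=\det(\tfrac13+U).$$
Let $\mathcal K$ be the convex set of symmetric endomorphisms $T$ of $E_y$ with $|T|^2\leq3$ and $|\tr T|\leq0.08$. It contains $\pm U(y)$ and $\widetilde U(y)$. For $T\in\mathcal K$,
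$$|\tfrac13-T|^2\leq\tfrac m9+3.06\leq mr^2,\qquad r=\tfrac58 .$$
Using \eqref{el2} along the segment from $-U$ to $\widetilde U$, we get
\begin{equation}\label{lip}
|\chi_+\circ\sigma-\chi_-|\leq\sqrt m\,r^{m-1}|\widetilde U+U| .
\end{equation}

On the other hand, put $\chi(x)=\det(x-U)=w^{-m}\psi(w(1+x))$. Then \eqref{psi} becomes
$$w^{-1}\dot\chi=(1+x)^n+(1+x)^2\partial_x\chi-\big(n(1+x)+2m+2\tr U\big)\chi .$$
For $x=\pm\frac13$, \eqref{el2} bounds the last two terms together by
$$\tfrac{16}9mr^{m-1}+\big(\tfrac43n+2m+0.16\big)r^m\leq0.4 .$$
Since $\chi_+=\chi(\frac13)$ and $\chi_-=(-1)^m\chi(-\frac13)$, \eqref{sd} yields
\begin{equation}\label{two}
\sd(\chi_+)\geq w\big((\tfrac43)^n-\tfrac12\big)\ep,\qquad\sd(\chi_-)\leq\tfrac12w\ep .
\end{equation}

As $\sigma$ preserves $\mu$,
$$\sd(\chi_+)=\sd(\chi_+\circ\sigma)\leq\sd(\chi_-)+\|\chi_+\circ\sigma-\chi_-\| .$$
Insert \eqref{half}, \eqref{lip} and \eqref{two}, and divide by $\ep>0$. Since $w\geq0.91$, we arrive at
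$$0.91^2\Big(\big(\tfrac43\big)^{m+1}-1\Big)\leq5m^{5/2}\big(\tfrac58\big)^{m-1}.$$
For $m=11$ the left side is greater than $25$ and the right side is less than $19$. For $m\geq11$ the left side increases and the right side decreases. This is a contradiction, so $\lambda$ is constant and $M$ is isoparametric. \qed

\section{Proof of Theorem \ref{complete}}

Let $n\geq12$ and suppose that $\lambda$ is not constant. Pass to the universal cover. Normalize as before, so that $H\geq0$ and $J=[1-\delta,1]$ is the closure of the range of $\lambda$.

We first check that Lemma \ref{point} remains true. The curvature of $M$ is bounded because $S$ is constant, and $|\nabla A|$ is constant by Simons' formula. Omori's principle \cite{Omo67} concerns a smooth function that is bounded above on a complete manifold with sectional curvature bounded below. It provides a maximizing sequence along which the gradient tends to $0$ and the Hessian has nonpositive upper limit.

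Apply it to $F(\lambda)=(-1)^m\det A$. Since $F$ is increasing on $J$ and $\dot F(1)>0$, the sequence has the same properties for $\lambda$. Along it, the left sides of \eqref{ell} and \eqref{crit} differ by $O(|\nabla\lambda|)$. Hence $b(1)\leq0$. The proof of Lemma \ref{point} then gives (a), (b) and $\dot F\geq0.98$ on $J$, with values at the endpoints of $J$ understood as limits. Omori's principle for $-\lambda$ now gives $b(1-\delta)\geq0$, and (c), (d) follow as before.

From $S\leq3.62$ and $0\leq H\leq1$ we get $\mathrm{Ric}\geq HA-A^2\geq-6$. By volume comparison, balls of radius $\rho$ have volume $O(\exp(\sqrt{6m}\,\rho))$. Fix $o\in M$ and let $\nu$ be the probability measure proportional to
$$\exp\big(-3\sqrt m\,\mathrm{dist}(o,\cdot)\big)\,\mu .$$
The hypersurface is locally a constant mean curvature graph of uniform size, so all covariant derivatives of $A$ are bounded by interior elliptic estimates. Thus all integrals below converge. For a smooth vector field $X$ with $X$ and $\Div X$ bounded, integration by parts with cutoffs gives
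\begin{equation}\label{weight}
\Big|\int\Div X\,d\nu\Big|\leq3\sqrt m\int|X|\,d\nu .
\end{equation}

Now define $\lambda_0$, $\ep$, $\|\cdot\|$ and $\sd$ using $\nu$. Write $\lesssim$ for an inequality up to a factor $m^\gamma$, with $\gamma$ an absolute constant. We repeat the proof of Lemma \ref{int}, with \eqref{weight} in place of the divergence theorem.
\begin{itemize}
\item The field in \eqref{I} has length $\lesssim Q^{1/2}$. After multiplication by $u$, the new term is $\lesssim\ep(\int Q)^{1/2}$, so $\int Q\lesssim\ep^2$. Integrating \eqref{I} gives $|\int b|\lesssim\ep$, and therefore $\|\varphi'+\tr G\|\lesssim\ep$.
\item The field in \eqref{II} has length $\lesssim(|\varphi'|+|N'|+|N|)|N|$. By Young's inequality, the terms containing $\varphi'$ and $N'$ are absorbed in the left side of \eqref{H2}. Thus $\|\tr G\|+\|N'\|\lesssim\ep$.
\item The field in \eqref{III} has length $\lesssim|G||N|$. Absorbing once more gives $\|G\|\lesssim\ep$.
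\end{itemize}
Hence $\|\mathcal E_1\|+\|\mathcal E_2\|\lesssim\ep$.

The flow of the unit field $e$ is complete and preserves $\mu$. Up to time $\pi/\kappa$ it moves each point by less than $4$. Composition with it therefore changes $\|\cdot\|$ and $\sd$ by a factor of at most $K=\exp(6\sqrt m)$. So \eqref{half} is replaced by $\|\widetilde U+U\|\leq Km^\gamma\ep$, and $\sd(\chi_+)\leq K\sd(\chi_+\circ\sigma)$. The estimates \eqref{lip} and \eqref{two} are unchanged. Together they give
$$w\Big(\big(\tfrac43\big)^{m+1}-\tfrac12\Big)\leq\tfrac12Kw+K^2m^{\gamma+1/2}\big(\tfrac58\big)^{m-1}.$$
Since $0.91\leq w\leq1.001$, this fails for all sufficiently large $m$. \qed

\end{document}
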